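\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint,geometry,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\title[Continuity for singular-degenerate heat capacities]{Harnack inequality and De Giorgi's continuity problem for parabolic equations with singular-degenerate heat capacities}
\author{Claude}
\date{Autonomous unpublished manuscript}

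\begin{document}

\begin{abstract}
We consider linear parabolic equations in divergence form with a measurable, uniformly elliptic conductivity $\bA(x,t)$ and a heat capacity $\beta(x)$ that may vanish or blow up. No Muckenhoupt, doubling, or smallness condition is imposed. We prove a Harnack inequality whose constant is a power of the averaged contrast of $\beta$, where the classical methods give an exponential. Consequently, all weak solutions are continuous if $\exp(\beta^\gamma+\beta^{-\gamma})$ is locally integrable for a large $\gamma$. The corresponding assertion for the conductivity, a form of which was conjectured by De Giorgi, was recently shown to be false. For $n\geq3$ our results are optimal up to the values of the powers: we construct a bounded discontinuous solution with a diagonal $\bA$ and with $1\le\beta(x)\le|\log|x||^{\kappa}$. The proofs rest on an entropy estimate along a forward and a backward heat flow, and on a multi-scale barrier construction.
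\end{abstract}
\maketitle

\section{Introduction}
\subsection{Problem settings and motivations}
Let $n\geq2$. Our subject is the continuity of weak solutions of
\begin{equation}\label{eqn}
\beta(x)u_t-\dv(\bA(x,t)\nabla u)=0
\end{equation}
in cylinders of $\R^n\times\R$. The conductivity $\bA$ is a measurable matrix, not necessarily symmetric, and for some $\nu\in(0,1)$,
\begin{equation}\label{ellip}
\bA(x,t)\xi\cdot\xi\geq\nu|\xi|^2,\qquad |\bA(x,t)\xi|\le\nu^{-1}|\xi|,\qquad \forall\,\xi\in\R^n.
\end{equation}
The heat capacity $\beta$ is positive almost everywhere, and both $\beta$ and $\beta^{-1}$ may be unbounded.

Fang and Phan \cite{FP} developed a well-posedness theory in Sobolev spaces for the operator in \eqref{eqn}. They require the mean oscillations of $\bA$ and $\beta$ to be small, and they require the Muckenhoupt condition
\begin{equation}\label{Ap}
[\beta^{-1}]_{A_{1+\frac2n}}=\sup_{B}\Big(\fint_B\beta^{\frac n2}dx\Big)^{\frac2n}\fint_B\beta^{-1}dx\le M_0,
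\end{equation}
where the supremum is over all balls. Condition \eqref{Ap} bounds the contrast of $\beta$ by one number at all scales. We ask what happens if the contrast is allowed to grow and $\bA$ is only measurable. How singular or degenerate can the heat capacity be before the temperature ceases to be continuous?

For the conductivity in elliptic equations, this question was raised by De Giorgi \cite{DG}, who conjectured that exponential integrability implies continuity. Guerra \cite{Gu} has disproved the conjecture for $n\geq3$. The H\"older exponent can be exponentially small in the ellipticity constant, and double-exponential integrability is needed. For the heat capacity, the classical arguments lead to the same exponential and double-exponential scales. We show that the true scales are different: the H\"older exponent is a power of the contrast, and the threshold for continuity lies in the exponential classes.

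\subsection{Main results}
Fix $q\in(\frac n2,\infty)$ and $s\in(0,\infty)$. For $x_0\in\R^n$ and $r>0$, let
\[
\Psi_{\beta,x_0}(r)=\Big(\fint_{B_r(x_0)}\beta^qdx\Big)^{\frac1q},\qquad
\M_{\beta,x_0}(r)=2\Psi_{\beta,x_0}(r)\Big(\fint_{B_r(x_0)}\beta^{-s}dx\Big)^{\frac1s}.
\]
We call $\M_{\beta,x_0}(r)$ the \emph{contrast} of $\beta$ in $B_r(x_0)$. It is at least $2$, and it is finite exactly when $\beta^q+\beta^{-s}$ is integrable in this ball. For $z_0=(x_0,t_0)$, we use weighted cylinders modeled on those of \cite{FP}, together with the standard ones:
\[
Q_{r,\beta}(z_0)=B_r(x_0)\times\big(t_0-r^2\Psi_{\beta,x_0}(r),t_0\big),\qquad
C_r(z_0)=B_r(x_0)\times(t_0-r^2,t_0).
\]
Both families increase with $r$. The center is omitted when it is the origin. For a bounded open set $O$ and an interval $\Gamma$, a \emph{weak solution} of \eqref{eqn} in $O\times\Gamma$ is a function $u\in L^2(\Gamma,W^{1,2}(O))$ such that
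\[
\int_{O\times\Gamma}\big(\bA\nabla u\cdot\nabla\varphi-\beta u\varphi_t\big)\,dxdt=0,\qquad\forall\,\varphi\in C_0^\infty(O\times\Gamma).
\]
Suprema, infima, and oscillations of solutions are essential ones.

Our first result is a Harnack inequality that depends polynomially on the contrast in a single ball.

\begin{theorem}\label{thm-H}
There are $\kappa\geq1$ and $c_0\in(0,\frac15)$, depending only on $n,\nu,q,s$, with the following property. Assume \eqref{ellip} and $M=\M_{\beta,x_0}(r)<\infty$, and set
\[
\tau=c_0M^{-1}r^2\Psi_{\beta,x_0}(r),\qquad B'=B_{M^{-\kappa}r}(x_0).
\]
Then every non-negative weak solution $u$ of \eqref{eqn} in $Q_{r,\beta}(z_0)$ satisfies
\[
\sup_{B'\times(t_0-4\tau,\,t_0-3\tau)}u\le M^\kappa\inf_{B'\times(t_0-\tau,\,t_0)}u.
\]
\end{theorem}

It gives a modulus of continuity of Wiener type.

\begin{theorem}\label{thm-osc}
There is $\kappa=\kappa(n,\nu,q,s)\geq1$ such that, if \eqref{ellip} holds and $\M_{\beta,x_0}(R)<\infty$, then every bounded weak solution $u$ of \eqref{eqn} in $Q_{R,\beta}(z_0)$ satisfies
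\begin{equation}\label{wiener}
\osc_{Q_{r,\beta}(z_0)}u\le2\exp\Big(-\int_r^R\M_{\beta,x_0}(\rho)^{-\kappa}\,\frac{d\rho}\rho\Big)\osc_{Q_{R,\beta}(z_0)}u,\qquad\forall\,r\in(0,R).
\end{equation}
\end{theorem}

In particular, a weight in the class \eqref{Ap} can be multiplied by any factor with enough exponential integrability.

\begin{corollary}\label{cor}
There is $\gamma=\gamma(n,\nu,M_0)>0$ with the following property. Let $\Omega\subset\R^n$ be open and bounded, and let $\beta=\beta_1\beta_2$, where $\beta_1$ satisfies \eqref{Ap} and
\[
\exp\big(\beta_2^\gamma+\beta_2^{-\gamma}\big)\in L^1_{\rm loc}(\Omega).
\]
If \eqref{ellip} holds, then every weak solution of \eqref{eqn} in $\Omega\times(0,T)$ has a continuous representative.
\end{corollary}

The next theorem shows that the corollary fails for small $\gamma$, already when $\beta_1\equiv1$.

\begin{theorem}\label{thm-ex}
Let $n\geq3$. There are $\nu\in(0,1)$, $\kappa_*>0$ and $t_*>0$ depending only on $n$, a diagonal matrix $\bA$ satisfying \eqref{ellip}, a function $\beta$ with
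\begin{equation}\label{log}
1\le\beta(x)\le|\log|x||^{\kappa_*}\quad\text{in }B_{1/4},
\end{equation}
and a weak solution $0\le u\le1$ of \eqref{eqn} in $B_{1/4}\times(-t_*,t_*)$ whose oscillation in every neighborhood of the origin is at least $\frac12$. The same assertion holds with $\beta^{-1}$ in place of $\beta$ in \eqref{log}.
\end{theorem}

In both examples, $\exp(\beta^\gamma+\beta^{-\gamma})\le e/|x|$ for $\gamma=1/\kappa_*$. Thus no integrability of powers of $\beta$ and $\beta^{-1}$ implies continuity.

Our last result concerns bounded heat capacities. Let $\alpha(n,\nu,M)$ be the supremum of all $\alpha$ such that
\begin{equation}\label{holder}
\osc_{C_r}u\le2(r/R)^\alpha\osc_{C_R}u,\qquad0<r<R,
\end{equation}
whenever \eqref{ellip} holds, $1\le\beta\le M$, and $u$ is a bounded weak solution of \eqref{eqn} in $C_R$.

\begin{theorem}\label{thm-exp}
There is $\kappa=\kappa(n,\nu)$ such that $\alpha(n,\nu,M)\geq M^{-\kappa}$ for all $M\geq2$. If $n\geq3$ and $\nu$ is as in Theorem \ref{thm-ex}, then there is $c=c(n)>0$ such that $\alpha(n,\nu,M)\le M^{-c}$ for all large $M$.
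\end{theorem}

We do not determine the best powers. In particular, we do not decide whether $\gamma=1$, the value in De Giorgi's formulation, is admissible in Corollary \ref{cor} for every $\nu$. The optimality of the power scale for $n=2$ is also left open.

\subsection{Main difficulties and approaches}
The local boundedness estimate for \eqref{eqn} has a constant $M^N$. The loss in Moser's scheme \cite{Mo} occurs in the passage from negative to positive powers of $u$, where the lemma of Bombieri and Giusti \cite{BG} turns this constant into $\exp(M^N)$. We avoid that step. Suppose that $u$ is large on a set $E_1$ at time $t_1$ and small on a set $E_2$ at a later time $t_2$. We run the flow $\beta\rho_t=\Delta\rho$ forward from $E_1$ and backward from $E_2$, until the two densities nearly agree. Along these flows, the average of $\log u$ drops by at most a multiple of the entropy produced, plus errors that can be absorbed. The entropy is only logarithmic in the measures of $E_1$ and $E_2$, however irregular $\beta$ is. This gives Proposition \ref{prop-two}, from which the positive results follow.

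A counterexample cannot be stationary, since $\beta$ then drops out of the equation. Ours uses a medium with $K$ layers of geometrically increasing heat capacity, each of which responds on its own time scale. By changing $\bA$ once per layer, we let a hot set of exponentially small Newtonian capacity bring a region of unit size to almost its own temperature (Proposition \ref{prop-amp}). The error is of order $2^{-K}$, while the contrast is $e^{O(K)}$ and the ellipticity does not depend on $K$. Nested copies of this medium, alternately hot and cold, give Theorem \ref{thm-ex}.

\subsection{Relevant literature}
Harnack inequalities under conditions of Muckenhoupt type are proved in \cite{CS,FKS,GW}. The conormal problem for the operator of \cite{FP} is treated in \cite{FP2}, and equations in non-divergence form in \cite{CFP}. Under integrability conditions alone, the theory goes back to Trudinger \cite{Tr}; see \cite{AAD,BS1,BS2} for recent elliptic and parabolic results. For conductivities the Harnack constant is necessarily exponential, and for $n\geq3$ the double-exponential condition for continuity that results from \cite{AAD,Tr} is essentially optimal by \cite{Gu}. Earlier discontinuous solutions, and the statements of De Giorgi's conjectures, are in \cite{Zh}. We are not aware of an earlier polynomial bound in the heat capacity, or of an earlier example like Theorem \ref{thm-ex}.

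Several of our ingredients have a history. The use of entropy, and of averages of $\log u$ against a Gaussian, is due to Nash \cite{Na}; see also \cite{FS}. Niebel and Zacher \cite{NZ} estimate $\log u$ along explicit parabolic trajectories, whose role is played here by two heat flows adapted to $\beta$. Concentrating elliptic measure by a change of variables is an idea of Caffarelli, Fabes, and Kenig \cite{CFK}. The layered medium is also motivated by the fact that a random walk can be steered by conductances that depend on its past \cite{ABGK}.

\subsection{Organization of the paper}
Section \ref{sec-w} contains weighted inequalities and the local boundedness estimate, whose proof is in Appendix \ref{app}. The entropy estimates are in Section \ref{sec-ent}, and the positive results are derived in Section \ref{sec-H}. The barriers are built in Section \ref{sec-bar} and assembled in Section \ref{sec-ex}.

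\section{Weighted inequalities and local boundedness}\label{sec-w}

After a translation, the dilation $(x,t)\mapsto(rx,r^2\Psi_{\beta,x_0}(r)t)$, and a division of $\beta$ by $\Psi_{\beta,x_0}(r)$, the cylinder $Q_{r,\beta}(z_0)$ becomes $C_1$ and
\begin{equation}\label{norm}
\fint_{B_1}\beta^qdx=1,\qquad\fint_{B_1}\beta^{-s}dx\le M^s,\qquad M\geq2.
\end{equation}
We assume \eqref{ellip} and \eqref{norm} in this section and the next. The letter $N$ denotes constants depending only on $n,\nu,q,s$, unless stated otherwise. As $M\geq2$, multiplicative constants can be absorbed into $M^N$. We write
\[
d\mu=\beta\,dx,\qquad d\fm=(1+\beta)\,dxdt,\qquad a=\frac s{1+s},\qquad q'=\frac q{q-1}.
\]
Note that $\mu(B_1)\le|B_1|$. Since $q>\frac n2$, we can fix $p_*\in(2q',\infty)$ with $W^{1,2}(B_1)\subset L^{p_*}(B_1)$. Define $\sigma>1$ by
\begin{equation}\label{sigma}
\frac1{q'}=\frac{\sigma-1}a+\frac2{p_*}.
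\end{equation}

\begin{lemma}\label{lem-w}
For every measurable $E\subset B_1$, every $f\in W^{1,2}(B_1)$, and every $g\in W_0^{1,2}(B_1)$,
\begin{align}
|E|+\mu(E)&\le N(M\mu(E))^a,\label{meas}\\
N^{-1}\|f\|_{L^2(\mu)}^2\le\|f\|_{L^{p_*}}^2&\le N\|\nabla f\|_{L^2}^2+NM\|f\|^2_{L^2(\mu)},\label{sob}\\
\int_{B_1}|g|^{2\sigma}(1+\beta)\,dx&\le N\big(M\|g\|^2_{L^2(\mu)}\big)^{\sigma-1}\|\nabla g\|^2_{L^2}.\label{gn}
\end{align}
\end{lemma}

\begin{proof}
H\"older's inequality applied to $|f|^{2a}=(f^2\beta)^a\beta^{-a}$ gives, for every measurable $f$,
\begin{equation}\label{low}
\|f\|_{L^{2a}}^2\le NM\|f\|_{L^2(\mu)}^2.
\end{equation}
Taking $f=1_E$ and using $\mu(E)\le|B_1|$, we get \eqref{meas}. The first inequality in \eqref{sob} is H\"older's inequality. The second follows from the Sobolev--Poincar\'e inequality and \eqref{low}, because the mean $\bar f$ of $f$ satisfies $|\bar f|\le N\|f\|_{L^{2a}}+N\|f-\bar f\|_{L^2}$. Finally, by \eqref{sigma}, the left-hand side of \eqref{gn} is at most
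\[
\|1+\beta\|_{L^q}\|g\|_{L^{2a}}^{2(\sigma-1)}\|g\|_{L^{p_*}}^2,
\]
and we apply \eqref{low} and the Sobolev inequality.
\end{proof}

By \eqref{sob}, $W_0^{1,2}(B_1)$ embeds in $L^2(\mu)$. Hence a weak solution is continuous in time with values in $L^2_{\rm loc}(\mu)$, and we always use this representative. Since $\beta$ does not depend on $t$, the chain rule in the computations below is justified by mollification in time.

\begin{lemma}\label{lem-sup}
For every $p\in(0,2]$ there is $N=N(n,\nu,q,s,p)$ with the following property. If $B_d(x)\subset B_1$, $z=(x,t)$, and $v$ is a weak solution of \eqref{eqn} in $C_d(z)$, then
\[
\sup_{C_{d/2}(z)}v\le(M/d)^N\Big(\int_{C_d(z)}v_+^p\,d\fm\Big)^{1/p}.
\]
\end{lemma}

This is De Giorgi's iteration with the constants recorded; see Appendix \ref{app}.

\section{Entropy estimates}\label{sec-ent}

\subsection{The reference heat flow}
By \eqref{sob}, the form $\int_{B_1}|\nabla f|^2dx$ with domain $W^{1,2}(B_1)$ is a Dirichlet form on $L^2(B_1,\mu)$. Let $\mathcal P_t$ be its semigroup, which solves $\beta\rho_t=\Delta\rho$ with the Neumann condition. It is self-adjoint, it preserves positivity, and $\mathcal P_t1=1$. By the spectral theorem, $t\mapsto\mathcal P_tf$ is smooth from $(0,\infty)$ to $W^{1,2}(B_1)$, and
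\begin{equation}\label{spec}
t\|\partial_t\mathcal P_tf\|_{L^2(\mu)}+t^{3/2}\|\nabla\partial_t\mathcal P_tf\|_{L^2}\le N\|f\|_{L^2(\mu)}.
\end{equation}
For $E\subset B_1$ with $\mu(E)>0$, put
\[
\rho^E(\cdot,t)=\mu(E)^{-1}\mathcal P_t1_E.
\]
This is a bounded probability density with respect to $\mu$. We set $|\nabla\rho|^2/\rho=0$ where $\rho=0$.

\begin{lemma}\label{lem-flow}
The following assertions hold for $T\in(0,1]$.
\begin{itemize}
\item[(i)] $\displaystyle\int_0^T\!\!\int_{B_1}\frac{|\nabla\rho^E|^2}{\rho^E}\,dxdt\le\log\frac{|B_1|}{\mu(E)}$.
\item[(ii)] For every $\theta\in(0,1)$ there is $c=c(n,q,s,\theta)\in(0,1)$ such that
\[
\int_0^T\!\!\int_{B_1}\rho^E\,dxdt\le\theta\qquad\text{if }T\le c/M.
\]
\item[(iii)] Let $\alpha_0=\min\{\frac12,2-\frac nq\}$. If $\varrho\le\frac18$ and $E_1,E_2\subset B_{2\varrho}$, then
\[
\|\rho^{E_1}(\cdot,T)-\rho^{E_2}(\cdot,T)\|_{L^1(\mu)}\le(M/T)^N\varrho^{\alpha_0}.
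\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) Write $\rho=\rho^E$. For $\epsilon>0$,
\[
\frac d{dt}\int_{B_1}(\rho+\epsilon)\log(\rho+\epsilon)\,d\mu=-\int_{B_1}\frac{|\nabla\rho|^2}{\rho+\epsilon}\,dx.
\]
Integrate over $(0,T)$ and let $\epsilon\to0$. The quantity $\int\rho\log\rho\,d\mu$ equals $-\log\mu(E)$ at time $0$. By Jensen's inequality, it is at least $-\log\mu(B_1)$ at time $T$. This proves (i).

(ii) Let $g=\int_0^T\rho\,dt$. Then $g\in W^{1,2}(B_1)$, $\int g\,d\mu=T$, and
\begin{equation}\label{green}
\int_{B_1}\nabla g\cdot\nabla\varphi\,dx=\int_{B_1}\big(\rho(\cdot,0)-\rho(\cdot,T)\big)\varphi\,d\mu,\qquad\forall\,\varphi\in W^{1,2}(B_1).
\end{equation}
Put $k_0=\theta/(4|B_1|)$ and $\omega=|\{g>k_0\}|$. By \eqref{meas} and Chebyshev's inequality,
\[
\omega\le N(MT/k_0)^a\le N(c/k_0)^a.
\]
We first take $c$ so small that $\omega\le|B_1|/2$. For $k\geq k_0$, the function $\varphi=\min\{(g-k)_+,k\}$ then vanishes on at least half of $B_1$, and \eqref{green} gives $\|\nabla\varphi\|_{L^2}^2\le k$. Hence $\|\varphi\|^2_{L^{p_*}}\le Nk$, and so $|\{g>2k\}|\le Nk^{-p_*/2}$. It follows that
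\[
\int_{B_1}g\,dx\le2k_0|B_1|+\int_0^\infty\min\{\omega,Nk^{-p_*/2}\}\,dk\le\frac\theta2+N\omega^{1-2/p_*}.
\]
This is at most $\theta$ when $c$ is small.

(iii) Let $|f|\le1$ and $v(\cdot,t)=\mathcal P_tf$. For positive times, $v_t$ solves \eqref{eqn} with $\bA=I$. By \eqref{spec} and \eqref{sob}, its norm in $L^2(B_1\times(T/2,2T),\fm)$ is at most $(M/T)^N$. Lemma \ref{lem-sup}, applied to $\pm v_t$ with $d=\sqrt T/2$, gives $|v_t(\cdot,T)|\le(M/T)^N$ in $B_{1/2}$. Therefore
\[
|v(\cdot,T)|\le1,\qquad\|\Delta v(\cdot,T)\|_{L^q(B_{1/2})}=\|\beta v_t(\cdot,T)\|_{L^q(B_{1/2})}\le(M/T)^N.
\]
The interior $W^{2,q}$-estimate for the Laplacian and Morrey's embedding bound the $C^{\alpha_0}(B_{1/4})$-norm of $v(\cdot,T)$ by $(M/T)^N$. By self-adjointness, $\int f\rho^{E_i}(\cdot,T)\,d\mu$ is the $\mu$-average of $v(\cdot,T)$ over $E_i$. These two averages differ by at most $(M/T)^N\varrho^{\alpha_0}$. Taking the supremum over $f$ proves (iii).
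\end{proof}

\subsection{A logarithmic estimate along the flow}
Fix $\eta\in C_0^\infty(B_1)$ with $0\le\eta\le1$ and $\eta=1$ on $B_{1/2}$. The next lemma holds for both directions of the reference flow.

\begin{lemma}\label{lem-log}
There is $N_1=N_1(n,\nu)\geq1$ with the following property. Let $u\geq0$ be a weak solution of \eqref{eqn} in $C_1$, let $\epsilon\in(0,1)$, and put
\[
w=\log\frac{u+\epsilon}{u+1}.
\]
Let $-1<t'<t''<0$, and let $\rho(x,t)$ be either $\rho^E(x,t-t')$ or $\rho^E(x,t''-t)$. Then
\[
\Big[\int_{B_1}\eta^2\rho w\,d\mu\Big]_{t=t'}^{t=t''}\geq-N_1\int_{t'}^{t''}\!\!\int_{B_1}\Big(\frac{|\nabla\rho|^2}\rho+\rho\log\frac e\epsilon\Big)dxdt.
\]
\end{lemma}

\begin{proof}
Write $w=F(u)$. On $[0,\infty)$, we have $\log\epsilon\le F\le0$ and
\[
-F''(u)=\frac1{(u+\epsilon)^2}-\frac1{(u+1)^2}\geq F'(u)^2.
\]
Test \eqref{eqn} with $F'(u)\eta^2\rho$, and test the equation $\beta\rho_t=\pm\Delta\rho$ with $\eta^2w$. In the sense of distributions on $(t',t'')$, we obtain
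\[
\frac d{dt}\int\eta^2\rho w\,d\mu\geq\int\Big(\nu\eta^2\rho|\nabla w|^2-\bA\nabla w\cdot\nabla(\eta^2\rho)\mp\nabla\rho\cdot\nabla(\eta^2w)\Big)dx.
\]
An integration by parts gives
\[
\int\nabla\rho\cdot\nabla(\eta^2w)\,dx=\int\Big(\eta^2\nabla\rho\cdot\nabla w-\rho\nabla w\cdot\nabla(\eta^2)-\rho w\Delta(\eta^2)\Big)dx.
\]
Hence the time derivative is at least
\[
\int\Big(\nu\eta^2\rho|\nabla w|^2-N\eta|\nabla w|(|\nabla\rho|+\rho)-N\rho|w|\Big)dx.
\]
We apply Young's inequality, recalling that $\nabla\rho=0$ a.e.\ on $\{\rho=0\}$, and integrate in time. The endpoints are reached because $\rho$ and $\eta w$ are continuous in $L^2(\mu)$.
\end{proof}

\begin{proposition}\label{prop-two}
There are $c_0\in(0,\frac15)$, $\kappa_1\geq1$ and $p_0\in(0,1)$, depending only on $n,\nu,q,s$, such that the numbers $\tau=c_0/M$ and $\varrho=M^{-\kappa_1}$ satisfy $\varrho\le\frac18$, $\varrho^2\le\tau$, and have the following property. Let $u\geq0$ be a weak solution of \eqref{eqn} in $C_1$, let $0<k<l$, and let $t_1,t_2\in(-1,0)$ with $\tau\le t_2-t_1\le5\tau$. Then the sets
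\[
E_1=\{x\in B_{2\varrho}:u(x,t_1)\geq l\},\qquad E_2=\{x\in B_{2\varrho}:u(x,t_2)\le k\}
\]
satisfy $\mu(E_1)\mu(E_2)\le N(k/l)^{p_0}$.
\end{proposition}

\begin{proof}
Let $c$ be given by Lemma \ref{lem-flow}-(ii) for $\theta=1/(8N_1)$, and let $c_0=c/5$. The number $T=(t_2-t_1)/2$ lies between $c_0/(2M)$ and $c/M$. We can therefore choose $\kappa_1$ so that $\varrho\le\frac18$, $\varrho^2\le\tau$, and the right-hand side in Lemma \ref{lem-flow}-(iii) is at most $\frac14$.

We may assume that $l=1$, $k=\epsilon\in(0,1)$, and $\mu(E_1)\mu(E_2)>0$. Apply Lemma \ref{lem-log} on $(t_1,t_1+T)$ with $\rho^{E_1}(x,t-t_1)$, and on $(t_1+T,t_2)$ with $\rho^{E_2}(x,t_2-t)$. At the middle time $t_1+T$, the two integrals of $\eta^2\rho w$ differ by at most $\frac14\log\frac1\epsilon$. Adding the two inequalities and using Lemma \ref{lem-flow}-(i), (ii), we get
\begin{multline*}
\frac1{\mu(E_2)}\int_{E_2}w(\cdot,t_2)\,d\mu-\frac1{\mu(E_1)}\int_{E_1}w(\cdot,t_1)\,d\mu\\
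\geq-N_1\log\frac{|B_1|^2}{\mu(E_1)\mu(E_2)}-\frac14\log\frac e\epsilon-\frac14\log\frac1\epsilon.
\end{multline*}
Now $w(\cdot,t_2)\le\log(2\epsilon)$ on $E_2$ and $w(\cdot,t_1)\geq-\log2$ on $E_1$, so the left-hand side is at most $\log(4\epsilon)$. Thus
\[
\frac12\log\frac1\epsilon\le2+N_1\log\frac{|B_1|^2}{\mu(E_1)\mu(E_2)}.
\]
This is the assertion, with $p_0=1/(2N_1)$.
\end{proof}

\section{Harnack inequality and continuity of solutions}\label{sec-H}

\begin{proof}[Proof of Theorem \ref{thm-H}]
We may assume \eqref{norm}. Let $\tau$ and $\varrho$ be as in Proposition \ref{prop-two}, and put
\[
Q^+=B_\varrho\times(-\tau,0),\qquad Q^-=B_\varrho\times(-4\tau,-3\tau).
\]
Take any $k>2\inf_{Q^+}u$. The solution $v=k-u$ satisfies $v\le k$ and $\sup_{Q^+}v\geq k/2$. Lemma \ref{lem-sup} with $d=\varrho$ and $p=2$ shows that
\[
\fm\big(\{u\le k\}\cap(B_{2\varrho}\times(-2\tau,0))\big)\geq M^{-N}.
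\]
By Fubini's theorem and \eqref{meas}, there is $t_2\in(-2\tau,0)$ such that
\[
\mu\big(\{x\in B_{2\varrho}:u(x,t_2)\le k\}\big)\geq M^{-N}.
\]
We apply Proposition \ref{prop-two} with this $t_2$ and with every $t_1\in(-5\tau,-3\tau)$. Using \eqref{meas} once more, we find for $\hat Q=B_{2\varrho}\times(-5\tau,-3\tau)$ that
\[
\fm(\{u\geq l\}\cap\hat Q)\le M^N(k/l)^{ap_0},\qquad\forall\,l>k.
\]
For $p=ap_0/2$, it follows that $\int_{\hat Q}u^pd\fm\le M^Nk^p$. Lemma \ref{lem-sup} with this $p$ and $d=\varrho$ now gives $\sup_{Q^-}u\le M^Nk$. We let $k$ decrease to $2\inf_{Q^+}u$ and take $\kappa=\max\{\kappa_1,N+1\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-osc}]
Let $\omega(\rho)$ be the oscillation of $u$ in $Q=Q_{\rho,\beta}(z_0)$, and write $\M(\rho)=\M_{\beta,x_0}(\rho)$. Apply Theorem \ref{thm-H} to $u-\inf_Qu$ and to $\sup_Qu-u$, and add the results. This shows that the oscillation of $u$ in $B'\times(t_0-\tau,t_0)$ is at most $(1-\M(\rho)^{-\kappa})\omega(\rho)$. Moreover,
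\[
(\delta\rho)^2\Psi_{\beta,x_0}(\delta\rho)\le\delta^{2-n/q}\rho^2\Psi_{\beta,x_0}(\rho),\qquad\forall\,\delta\in(0,1).
\]
Hence there is $\kappa_0=\kappa_0(n,\nu,q,s)\geq1$ such that
\begin{equation}\label{step}
\omega(\delta\rho)\le(1-\delta)\omega(\rho)\qquad\text{for }\rho\le R\text{ and }\delta=\M(\rho)^{-\kappa_0}.
\end{equation}

We may assume that $\omega(r)>0$. On the interval $[\xi_0,\xi_1]=[\log\frac1R,\log\frac1r]$, define
\[
F(\xi)=-\log\omega(e^{-\xi}),\qquad l(\xi)=\kappa_0\log\M(e^{-\xi}).
\]
Then $F$ is non-decreasing. Let $G$ be the set of $\xi\in(\xi_0,\xi_1)$ with $\xi+l(\xi)<\xi_1$. For $\xi\in G$, \eqref{step} shows that the interval $[\xi,\xi+l(\xi)]$ has $dF$-measure at least $e^{-l(\xi)}$. For $\xi'$ in this interval, $e^{-l(\xi)}\le e^{\xi-\xi'}$. Therefore, by Fubini's theorem,
\[
\int_Ge^{-2l(\xi)}d\xi\le\int_{(\xi_0,\xi_1)}\int_{-\infty}^{\xi'}e^{\xi-\xi'}\,d\xi\,dF(\xi')\le F(\xi_1)-F(\xi_0).
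\]
Outside $G$, we have $l(\xi)\geq\xi_1-\xi$, so the integral of $e^{-2l}$ over the remaining set is at most $\frac12$. As $e^{1/2}<2$, we obtain \eqref{wiener} with $\kappa=2\kappa_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{Ap}, $\beta_1^{n/2}$ is an $A_{1+\frac n2}$ weight. The reverse H\"older inequality \cite[Theorem 7.2.2]{Gr} provides $q_1=q_1(n,M_0)>\frac n2$ such that
\[
\Big(\fint_B\beta_1^{q_1}dx\Big)^{1/q_1}\fint_B\beta_1^{-1}dx\le N(n,M_0)\quad\text{for all balls }B.
\]
Fix $q\in(\frac n2,q_1)$ and $s=\frac12$, let $\kappa$ be as in Theorem \ref{thm-osc}, and put $\gamma=4\kappa$. Let $x_0$ range over a compact subset of $\Omega$, let $R$ be small, and allow the constants to depend on these choices and on $\beta_2$. With $\frac1p=\frac1q-\frac1{q_1}$, H\"older's inequality gives, for $\rho\le R$,
\[
\M_{\beta,x_0}(\rho)\le N\Big(\fint_{B_\rho(x_0)}\beta_2^pdx\Big)^{1/p}\Big(\fint_{B_\rho(x_0)}\beta_2^{-p}dx\Big)^{1/p}.
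\]
Let $f=\beta_2^{\pm1}$. Where $f^\gamma\geq2n|\log\rho|$, we have $f^p\le Ne^{f^\gamma/2}\le N\rho^ne^{f^\gamma}$. Hence $\fint_{B_\rho(x_0)}f^pdx\le N|\log\rho|^{p/\gamma}$, and
\[
\M_{\beta,x_0}(\rho)^{-\kappa}\geq N^{-1}|\log\rho|^{-1/2}.
\]
The solution is locally bounded by Lemma \ref{lem-sup}. Thus \eqref{wiener} yields
\[
\osc_{Q_{r,\beta}(z_0)}u\le N\exp\big(-N^{-1}|\log r|^{1/2}\big)
\]
for small $r$, locally uniformly in $z_0$. Every point of $\Omega\times(0,T)$ is interior to such cylinders with arbitrarily small $r$, and the assertion follows.
\end{proof}

\section{Barriers in a layered medium}\label{sec-bar}

From now on, $n\geq3$. We write $x=(x',y)$ with $y=x_n$, put $e_n=(0,1)$, and identify $m\in\Z^{n-1}$ with $(m,0)$. Let $\jb x=1+|x|$, so that $\jb{x+z}\le\jb x\jb z$. The letter $N$ denotes constants depending only on $n$. Recall that $1/|x|$ is superharmonic.

We use the comparison principle in the following form. Let $v$ be a weak solution and $V$ a weak supersolution in $O\times(t',t'')$. Suppose that $v\le V$ at time $t'$, and that $v-V$ is continuous near $\partial O\times[t',t'']$ and non-positive on this set. Then $v\le V$. Indeed, $(v-V-\epsilon)_+$ vanishes near $\partial O$ and is an admissible test function, so no regularity of $\partial O$ is needed.

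\subsection{A barrier for one layer}
For $y>0$ and an integer $L\geq8$, define
\[
\phi(x)=\jb x^{1/4}\max\{1,1/y\}^{1/4},\qquad\phi_L(x)=\min_{m\in\Z^{n-1}}\jb m^{1/4}\phi\big(L(x-m)\big).
\]
Choose $\chi\in C^\infty(\R)$ with $\chi'>0$, $\chi(\xi+1)=\chi(\xi)+1$, $\chi(0)=0$, and
\[
\chi\big([\tfrac1L,1-\tfrac1L]\big)=[\tfrac12-\tfrac1L,\tfrac12+\tfrac1L].
\]
Let $\Xi(x)=(\chi(x_1),\dots,\chi(x_{n-1}),y)$ and $J=\prod_{i<n}\chi'(x_i)$, and put
\[
\bA_0=J\operatorname{diag}\big(\chi'(x_1)^{-2},\dots,\chi'(x_{n-1})^{-2},1\big),\qquad\cL=\dv(\bA_0\nabla\,\cdot\,).
\]
The matrix $\bA_0$ is smooth, uniformly elliptic, $\Z^{n-1}$-periodic, and independent of $y$. The map $\Xi$ is bi-Lipschitz, $|\Xi(x)-x|\le\sqrt n$, and
\begin{equation}\label{pull}
\cL(g\circ\Xi)=J\,(\Delta g)\circ\Xi.
\end{equation}
For $b\geq L^3$, the layered heat capacity is
\[
\beta_0(y)=b^k\quad\text{for }L^{-k-1}<y\le L^{-k},\quad k\in\Z.
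\]
It is essential that the constant $N_0$ below does not depend on $L$.

\begin{lemma}\label{lem-one}
There is $N_0=N_0(n)\geq1$ with the following property. For every integer $L\geq8$, there are $S\geq1$, $b\geq L^3$, and a smooth function $U$ on $\{y>0\}\times[0,S]$ such that
\begin{itemize}
\item[(i)] $\beta_0U_t\geq\cL U$;
\item[(ii)] $U(\cdot,0)\geq\phi_L$, $U(\cdot,S)\le N_0\phi$, and $U\geq\jb x^{1/4}$;
\item[(iii)] $U_t\geq0$ where $y\le1/L$.
\end{itemize}
In particular, $\phi_L\le N_0\phi$ where $y\le1/L$.
\end{lemma}

\begin{proof}
\textbf{Step 1}. We define three stationary functions. In the half-space $y>0$, let
\[
g_1(\xi,y)=\sum_{i<n}\operatorname{Re}\,(1+y+\mathrm i\xi_i)^{1/2},\qquad
g_2(\xi,y)=\sum_{i<n}\operatorname{Re}\big(1+e^{2\pi\mathrm i(\xi_i+\mathrm iy)}\big)^{-1/2},
\]
with principal branches. These functions are harmonic. The numbers in parentheses have positive real parts, so each summand is comparable to the modulus of the corresponding power. Consequently, $W=(g_1\circ\Xi)^{1/2}$ and $g_2$ satisfy
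\[
N^{-1}\jb x^{1/4}\le W\le N\jb x^{1/4},\qquad N^{-1}\le g_2\le N\max\{1,1/y\}^{1/2}.
\]
Let $y_0=L^{-1}-L^{-2}$. Choose smooth functions $\zeta,\vartheta:(0,\infty)\to[0,1]$ such that
\begin{align*}
&\zeta=1,\quad\vartheta=0&&\text{for }y\le\tfrac1{2L},\\
&\vartheta\le1/L&&\text{for }y\le\tfrac1L,\\
&\zeta=0,\quad\vartheta^2=(y-y_0)/(1+y-y_0)&&\text{for }y\geq\tfrac1L.
\end{align*}
Set
\[
H=W(g_2\circ\Xi)^{1/2},\qquad Z=Wy^{-1/4}\zeta(y),\qquad G=W\vartheta(y).
\]
Then $H+Z+G\le N\phi$. For positive functions $f,g$, we have
\[
\Delta\sqrt{fg}\le\tfrac12\sqrt{fg}\,(\Delta f/f+\Delta g/g).
\]
Together with \eqref{pull}, this gives
\begin{equation}\label{super}
\cL H\le0\quad\text{for }y>0,\qquad\cL G\le-J(1+y)^{-3}G\quad\text{for }y>1/L.
\end{equation}

\smallskip\noindent
\textbf{Step 2}. We claim that
\begin{equation}\label{major}
\phi_L\le N(H+Z+LG).
\end{equation}
Let $d=\dist(x',\Z^{n-1})\le\sqrt n$. Using a nearest lattice point in the definition of $\phi_L$, we see that
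\[
\phi_L\le NW(1+Ld+Ly)^{1/4}\max\{1,1/(Ly)\}^{1/4}.
\]
If $y\le\frac1{2L}$, the right-hand side is at most $NWy^{-1/4}=NZ$.

If $\frac1{2L}\le y\le\frac2L$, it is at most $NW(1+Ld)^{1/4}$. When $\dist(x_i,\Z)\le1/L$ for all $i<n$, this is at most $NW\le NH$. Otherwise, some $\chi(x_i)$ lies within $1/L$ of $\frac12+\Z$. Then $|1+e^{2\pi\mathrm i(\chi(x_i)+\mathrm iy)}|\le6\pi/L$, so $g_2\circ\Xi\geq N^{-1}L^{1/2}$, and again $\phi_L\le NH$.

If $y\geq\frac2L$, we take $m=0$ to get $\phi_L\le NL^{1/4}W$. As $\vartheta\geq(2L)^{-1/2}$ there, $\phi_L\le NLG$. This proves \eqref{major}.

\smallskip\noindent
\textbf{Step 3}. Fix $N_2=N_2(n)\geq1$ with $W\le(N_2-1)H$. Let $S=\max\{1,8L/\inf J\}$ and
\[
U=\Big(1+\frac{N_2t}S\Big)(H+Z)+\Big(1+L-\frac{Lt}S\Big)G.
\]
By \eqref{major} and the bounds of Step 1, assertion (ii) holds after $U$ is multiplied by a constant depending only on $n$. This multiplication does not affect (i) and (iii).

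Where $y>1/L$, we have $Z=0$ and $\beta_0\le\min\{1,y^{-3}\}\le8(1+y)^{-3}$. Hence, by \eqref{super},
\[
\beta_0U_t\geq-8(1+y)^{-3}LG/S\geq-J(1+y)^{-3}G\geq\cL U.
\]
Where $y\le1/L$, we have $LG\le W$, so that $SU_t\geq H+Z$. This proves (iii). In this region, with constants $N_L$ depending on $n$ and $L$ but not on $b$,
\[
U_t\geq N_L^{-1}\phi,\qquad\cL U\le N_L\big(|\cL Z|+|\cL G|\big)\le N_Ly^{-2}\phi,\qquad\beta_0y^2\geq bL^{-4}.
\]
For the second estimate we used that the first and second derivatives of $W$ are bounded. Thus (i) holds there too, once $b$ is large.
\end{proof}

\subsection{Heating from a small set}
We now fix an integer
\begin{equation}\label{L}
L\geq2(2N_0)^{4n+4}\sum_{m\in\Z^{n-1}}\jb m^{-n}.
\end{equation}
From here on, $L$, $S$, $b$, $\bA_0$, and the bi-Lipschitz constant $\Lambda\geq1$ of $\Xi$ depend only on $n$.

For a word $\bm=(m_0,\dots,m_{k-1})$ of length $k\geq0$ with letters in $\Z^{n-1}$, let
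\[
z_\bm=\sum_{i<k}L^{-i}m_i,\qquad[\bm]=\prod_{i<k}\jb{m_i}.
\]
Then $\jb{z_\bm}\le[\bm]$ and $L^kz_\bm\in\Z^{n-1}$. With minima taken over words of length $k$, define
\[
\Phi_k(x)=\min_\bm\,[\bm]^{1/4}\phi\big(L^k(x-z_\bm)\big).
\]
We have $\Phi_0=\phi$ and
\begin{equation}\label{rec}
\Phi_{k+1}(x)=\min_\bm\,[\bm]^{1/4}\phi_L\big(L^k(x-z_\bm)\big).
\end{equation}

Given an integer $K\geq2$, put $R=(2N_0)^{4K}$ and $\ell=RL^{-K}$. Let $\mathcal Z$ be the set of points $z_\bm$ with $\bm$ of length $K$ and $[\bm]\le R$, and define
\[
E=\bigcup_{z\in\mathcal Z}\overline{B_\ell(z)},\qquad\D=\big(B_R\cap\{y>L^{-K}\}\big)\cup E.
\]
Since $1\le\#\mathcal Z\le\sum_\bm(R/[\bm])^n$, it follows from \eqref{L} that
\begin{equation}\label{cap}
\ell\le\ell\,\#\mathcal Z\le2^{-K}.
\end{equation}
In particular, $B_{1/2}(e_n)\subset\D\setminus E$ and $\D\subset B_R$. If $x\notin E$, then each word of length $K$ satisfies $[\bm]>R$ or $L^K|x-z_\bm|>R$. Hence
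\begin{equation}\label{off}
\Phi_K\geq R^{1/4}\quad\text{on }\{y>0\}\setminus E.
\end{equation}
Define times $0=T_K<\dots<T_0$ by $T_k=T_{k+1}+Sb^kL^{-2k}$, and let
\[
\bA^{K}(x,t)=\bA_0(L^kx)\quad\text{for }T_{k+1}\le t<T_k,\quad0\le k<K.
\]
The ellipticity constant of $\bA^K$ depends only on $n$. Finally, fix $P_0=P_0(n)$ so large that, for every $K\geq2$, the number $P=P_0^K$ satisfies
\begin{equation}\label{P}
\max\{2^K,R,L^K,T_0,\Lambda^{2K}\}\le P,\qquad P^{-1}\le\beta_0\le P\quad\text{on }[L^{-K},R].
\end{equation}

\begin{proposition}\label{prop-amp}
Let $r\in(0,\frac14)$ and $O=\D\setminus(E\cup\overline{B_r(e_n)})$. Let $v$ be continuous on $\overline O\times[0,T_0]$ and a weak solution of
\[
\beta_0v_t-\dv(\bA^K\nabla v)=0\quad\text{in }O\times(0,T_0).
\]
If $v\le1$, and if $v\le0$ on $(E\cap\partial O)\times[0,T_0]$, then
\[
v(x,T_0)\le2^{-K}\phi(x)+\frac{Pr}{|x-e_n|},\qquad\forall\,x\in O.
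\]
\end{proposition}

\begin{proof}
We prove by downward induction on $k$ that
\begin{equation}\label{ind}
v(x,T_k)\le R^{-1/4}N_0^{K-k}\Phi_k(x)+\frac{\Lambda^{2(K-k)}r}{|x-e_n|}\quad\text{in }O.
\end{equation}
For $k=K$, this follows from \eqref{off}. For $k=0$, it gives the proposition.

Assume \eqref{ind} for $k+1$. Fix a word $\bm$ of length $k$, let $\Xi_k(x)=L^{-k}\Xi(L^kx)$, and define
\begin{align*}
V_\bm(x,t)&=[\bm]^{1/4}U\big(L^k(x-z_\bm),L^{2k}b^{-k}(t-T_{k+1})\big),\\
V(x,t)&=R^{-1/4}N_0^{K-k-1}V_\bm(x,t)+\frac{\Lambda^{2(K-k)-1}r}{|\Xi_k(x)-\Xi_k(e_n)|}.
\end{align*}
Since $\beta_0(y)=b^k\beta_0(L^ky)$ and $\bA_0$ is periodic, Lemma \ref{lem-one}-(i) and \eqref{pull} show that $V$ is a supersolution in $O\times(T_{k+1},T_k)$. By \eqref{rec}, $V_\bm(\cdot,T_{k+1})\geq\Phi_{k+1}$. Hence $v\le V$ at time $T_{k+1}$.

We check the four parts of $\partial O$. On $E$, we have $v\le0\le V$. On $\partial B_r(e_n)$, the last term of $V$ is at least $1$. On $\partial B_R$,
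\[
V_\bm^4\geq[\bm]\jb{x-z_\bm}\geq\jb x\geq R,
\]
so $V\geq1$. On the plane $y=L^{-K}$, we have $L^iy\le1/L$ for all $i<K$. There, Lemma \ref{lem-one} and \eqref{rec} give $V_\bm\geq\Phi_{k+1}$ at all times, and $\Phi_{i+1}\le N_0\Phi_i$ for $i<K$. Thus $N_0^{K-k-1}V_\bm\geq\Phi_K$, and \eqref{off} gives $V\geq1$ outside $E$.

By comparison, $v\le V$ at time $T_k$. We use $U(\cdot,S)\le N_0\phi$ and minimize over $\bm$ to obtain \eqref{ind} for $k$.
\end{proof}

\subsection{Retention of heat}
A ball of large heat capacity keeps its temperature up to its surface.

\begin{lemma}\label{lem-keep}
Let $0<d\le\ell$. Assume \eqref{ellip}, $|\nabla_x\bA|\le N_*/d$, and $\beta\geq\beta_*>0$ in $B_\ell$. Let $v$ be a weak solution of \eqref{eqn} in $B_{\ell+d}\times(0,T)$, continuous on the closure, with $v\le1$ and $v(\cdot,0)\le0$. Then, for every $\epsilon\in(0,\frac12)$,
\[
v\le N(n,\nu,N_*)\Big(\epsilon+\frac T{\epsilon\beta_*d^2}\Big)\quad\text{on }\overline{B_\ell}\times[0,T].
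\]
\end{lemma}

\begin{proof}
In this proof, $N$ also depends on $\nu$ and $N_*$. Let $\xi=(|x|-\ell)/d$. For a non-decreasing function $g$ and $\xi\geq-\frac12$,
\[
\dv\big(\bA\nabla[g(\xi)]\big)\le d^{-2}\Big(\frac{\bA x\cdot x}{|x|^2}\,g''(\xi)+Ng'(\xi)\Big).
\]
With $k=\max\{1,N/\nu\}$, take the $C^{1,1}$ function
\[
g(\xi)=k\epsilon^{-1}(\xi+\epsilon)_+^2\quad\text{for }\xi\le0,\qquad g(\xi)=k\epsilon+2(1-e^{-k\xi})\quad\text{for }\xi\geq0.
\]
The divergence above is non-positive outside $B_\ell$ and at most $N/(\epsilon d^2)$ in $B_\ell$. Therefore $g(\xi)+Nt/(\epsilon\beta_*d^2)$ is a non-negative supersolution. Since $g(1)\geq1$, it dominates $v$.
\end{proof}

\section{Discontinuous solutions and proofs of Theorems \ref{thm-ex} and \ref{thm-exp}}\label{sec-ex}

\subsection{The coefficients and the solution}
Let $K_1,K_2,\dots$ be integers with $0\le K_{j+1}-K_j\le2$. We assume that $K_1$ is large depending on $n$. Unless stated otherwise, the constants $N$ below do not depend on the sequence. Put $P_j=P_0^{K_j}$, so that $P_j\le P_{j+1}\le NP_j$. Let either $\lambda_j=P_j$ for all $j$, or $\lambda_j=P_j^{-15}$ for all $j$. Define
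\[
r_1=P_1^{-5},\qquad r_{j+1}=P_j^{-5}r_j,\qquad x^j=-\sum_{i\geq j}r_ie_n,\qquad h_j=\lambda_jr_j^2.
\]
Then $x^{j+1}=x^j+r_je_n$ and
\begin{equation}\label{h}
N^{-1}P_j^{-10}\le h_{j+1}/h_j\le NP_j^{-10}.
\end{equation}
The \emph{$j$-th variables} are obtained by replacing $x$ with $(x-x^j)/r_j$ and measuring time in units of $h_j$. In these variables, the heat capacity in \eqref{eqn} is $\beta/\lambda_j$.

Let $\D_j$ and $E_j$ be the sets that coincide in the $j$-th variables with the sets $\D$ and $E$ for $K=K_j$. By \eqref{P},
\begin{equation}\label{nest}
\D_{j+1}\subset B_{NP_j^{-4}}(e_n)\subset B_{1/8}(e_n)\quad\text{in the $j$-th variables.}
\end{equation}
Thus the sets $\D_j$ decrease to $\{0\}$, and $\D_j\subset B_{4^{-j}}$. Put $\beta=1$ outside $\D_1$ and, in the $j$-th variables,
\[
\beta/\lambda_j=P_j^{15}\quad\text{on }E_j,\qquad\beta/\lambda_j=\beta_0(y)\quad\text{on }\D_j\setminus(E_j\cup\D_{j+1}).
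\]
By \eqref{P}, according to the choice of $\lambda_j$,
\begin{equation}\label{size}
1\le\beta\le P_j^{16}\quad\text{or}\quad1\le\beta^{-1}\le P_j^{16}\qquad\text{on }\D_j\setminus\D_{j+1}.
\end{equation}

Next, let $T_{0,j}$ be the time $T_0$ for $K=K_j$. Define $t_1<t_1'<t_2<t_2'<\dots$ by
\[
t_j'=t_j+h_jT_{0,j},\qquad t_{j+1}=t_j'+h_{j+1}P_{j+1}^8,\qquad\lim_{j\to\infty}t_j=0.
\]
This is possible by \eqref{h} and \eqref{P}, and $h_j\le|t_j|\le Nh_jP_j$. For $t\in[t_j,t_j')$, we let $\bA$ be the matrix $\bA^{K_j}$ in the $j$-th variables, started at time $t_j$. At all other times, $\bA=I$. Then $\bA$ is diagonal and satisfies \eqref{ellip} with $\nu=\nu(n)$.

Let $u_0$ be a continuous function with values in $[0,1]$ which, in the first variables, equals $1$ on $B_{1/4}(e_n)$ and $0$ outside $B_{1/2}(e_n)$. By \eqref{size} and the definition of $r_j$, we have $\beta\in L^n(B_1)$. The Galerkin method gives a solution $u$ of \eqref{eqn} in $B_1\times(t_1,1)$ with zero lateral data and $u(\cdot,t_1)=u_0$. By the maximum principle, $0\le u\le1$.

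Away from $x=0$, both $\beta$ and $\beta^{-1}$ are locally bounded, so $u$ is continuous there by Corollary \ref{cor}. It is continuous up to $t=t_1$ where, in addition, $u_0$ is locally constant, since near such points it extends by that constant to earlier times. This is all the continuity that the comparisons below require.

Let $\sigma_j=0$ for odd $j$ and $\sigma_j=1$ for even $j$, and put
\[
\delta_j=\max_{E_j\times[t_j,t_j']}|u-\sigma_j|.
\]

\begin{proposition}\label{prop-cycle}
If $K_1$ is sufficiently large, then $\delta_1+\delta_2\le N2^{-K_1}$ and
\[
\delta_{j+2}\le\delta_j+N2^{-K_j},\qquad\forall\,j\geq1.
\]
\end{proposition}

\begin{proof}
Fix $j$, and write $P=P_j$ and $\epsilon=2^{-K_j}\geq1/P$. The function $v=|u-\sigma_j|-\delta_j$ is affine in $u$. It therefore solves \eqref{eqn}, and $v\le1$. In each step, time is counted from the beginning of the interval under consideration.

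\smallskip\noindent
\textbf{Step 1}. We work on $[t_j,t_j']$ in the $j$-th variables, where $v\le0$ on $E_j$. By \eqref{nest}, Proposition \ref{prop-amp} applies with $r=NP^{-4}$. It gives
\begin{equation}\label{s1}
v(x,t_j')\le N\epsilon+\frac{NP^{-3}}{|x-e_n|}\quad\text{in }B_{1/2}(e_n).
\end{equation}
Inside $B_r(e_n)$, this holds because the right-hand side is at least $1$.

\smallskip\noindent
\textbf{Step 2}. We work on $[t_j',t_{j+1}]$ in the $(j+1)$-th variables. The interval has length $T=P_{j+1}^8$, and $\bA=I$ on it. Estimate \eqref{s1} says that initially $v\le N\epsilon+NP^2/|x|$ in $B_{P^5/2}$. The annulus $\{P^2<|x|<P^5/2\}$ does not meet $\D_{j+1}$, and the heat capacity $\tilde\beta=\beta/\lambda_{j+1}$ is at least $N^{-1}$ there. Hence, for a suitable $N\geq1$,
\[
N\epsilon+NP^2/|x|+4P^{-10}(|x|^2+Nt)
\]
is a supersolution in the annulus. It dominates $v$ initially and is at least $1$ on both boundary spheres. As $T\le NP^8$, we conclude that
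\begin{equation}\label{s2}
v\le N\epsilon\quad\text{on }\partial B_{P^3}\times[0,T].
\end{equation}

Let $O=B_{P^3}\setminus E_{j+1}$, and let $g\geq0$ be the Newtonian potential of $\tilde\beta1_O$, so that $-\Delta g=\tilde\beta$ in $O$. In $O\setminus\D_{j+2}$ we have $\tilde\beta\le NP$, so this set contributes at most $NP^7$ to $g$. For $i\geq j+2$, the set $\D_i\setminus\D_{i+1}$ contributes at most
\[
N\frac{\lambda_iP_i^{15}}{\lambda_{j+1}}\Big(\frac{r_iP_i}{r_{j+1}}\Big)^2=N\frac{h_i}{h_{j+1}}P_i^{17}.
\]
By \eqref{h}, these numbers sum to at most $NP^7$. Thus $g\le NP^7$.

With $\mathcal Z$ and $\ell$ taken for $K=K_{j+1}$, the function
\[
V=N\epsilon+\sum_{z\in\mathcal Z}\frac\ell{|x-z|}+1-\frac tT+\frac{g(x)}T
\]
is a supersolution in $O\times(0,T)$. It is at least $1$ initially and on $\partial E_{j+1}$, and it dominates $v$ on $\partial B_{P^3}$ by \eqref{s2}. Hence $v\le V$. At $t=T$, using \eqref{cap} and $g/T\le N/P$, we obtain
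\begin{equation}\label{s3}
v(\cdot,t_{j+1})\le N\epsilon\quad\text{in }B_{1/2}(e_n).
\end{equation}

\smallskip\noindent
\textbf{Step 3}. We work on $[t_{j+1},t_{j+2}']$ in the $(j+2)$-th variables. By \eqref{h} and \eqref{P}, this interval has length at most $NP^{11}$, and on it
\[
|\nabla_x\bA|\le NL^{K_{j+2}}\le NP_{j+2}.
\]
Let $d=1/P_{j+2}$, which does not exceed the radius of the balls forming $E_{j+2}$. The $d$-neighborhood of $E_{j+2}$ lies in the region where \eqref{s3} holds. We apply Lemma \ref{lem-keep} to $v-N\epsilon$ around each of these balls, with $\beta_*=P_{j+2}^{15}$ and with $1/P$ as the small parameter. This gives
\[
v\le N\epsilon+N\big(P^{-1}+P\cdot P^{11}\cdot P^{-15}\cdot P^2\big)\le N\epsilon\quad\text{on }E_{j+2}\times[t_{j+1},t_{j+2}'].
\]
Since $\sigma_{j+2}=\sigma_j$, the asserted bound for $\delta_{j+2}$ follows.

Finally, $u_0=\sigma_i$ on the corresponding neighborhood of $E_i$ for $i=1,2$. The argument of Step 3, started at time $t_1$, therefore gives $\delta_1+\delta_2\le N/P_1$.
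\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm-ex}]
Take $K_j=K_1+\lfloor2\log_2j\rfloor$. Then $\sum_j2^{-K_j}\le4\cdot2^{-K_1}$. By Proposition \ref{prop-cycle}, we can fix $K_1=K_1(n)$ so that $\delta_j\le\frac14$ for all $j$. The sets $E_j\times[t_j,t_j']$ have positive measure and converge to the origin of $\R^{n+1}$. On them, $u\le\frac14$ for odd $j$ and $u\geq\frac34$ for even $j$. This proves the assertion on the oscillation, with $t_*=|t_1|$.

With $K_1$ fixed, we have $P_j^{16}\le Nj^N\le(j\log4)^{\kappa_*}$ for some $\kappa_*=\kappa_*(n)$. Since $|\log|x||\geq j\log4$ on $\D_j$, the two alternatives in \eqref{size} give \eqref{log} for $\beta$ and for $\beta^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-exp}]
For the lower bound, take $q=n$ and $s=1$. If $1\le\beta\le M$, then $\M_{\beta,0}\le2M\le M^2$ and $C_r\subset Q_{r,\beta}\subset C_{Mr}$. By \eqref{step}, with $\delta=M^{-2\kappa_0-1}$,
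\[
\osc_{C_{\delta\rho}}u\le(1-\delta)\osc_{C_\rho}u,\qquad\forall\,\rho\le R.
\]
For $\alpha=\delta^2$, we have $\delta^\alpha\geq e^{-\delta}\geq\max\{1-\delta,\frac12\}$. Iterating the last estimate gives \eqref{holder} with this $\alpha$.

For the upper bound, let $M$ be large, and let $K$ be the largest integer such that $P=P_0^K$ satisfies $P^{16}\le M$. Take $K_j=K$ and $\lambda_j=P$ for all $j$, so that $1\le\beta\le M$. By Proposition \ref{prop-cycle}, there is an integer $j\geq N^{-1}2^K$ with $\delta_j,\delta_{j+1}\le\frac14$. Hence $\osc_{C_r}u\geq\frac12$ for $r=NPr_j$. On the other hand, $u$ solves \eqref{eqn} in $C_{r_1}$, since $|t_1|\geq h_1\geq r_1^2$, and
\[
r/r_1=NP^{6-5j}\le e^{-j}.
\]
If \eqref{holder} holds with an exponent $\alpha>0$, then $\frac12\le2e^{-\alpha j}$. Therefore $\alpha\le N2^{-K}\le M^{-c}$ for some $c=c(n)>0$ and all large $M$.
\end{proof}

\appendix
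\section{Proof of Lemma \ref{lem-sup}}\label{app}

\begin{proof}
We omit the center $z$. Let $k\geq0$, and let $0\le\varphi\le1$ be a smooth function that vanishes near the parabolic boundary of $C_d$. Testing \eqref{eqn} with $\varphi^2(v-k)_+$, we find that $f=\varphi(v-k)_+$ satisfies
\[
\sup_t\int f^2d\mu+\int_{C_d}|\nabla f|^2dxdt\le N\int_{C_d}(v-k)_+^2\big(|\nabla\varphi|^2+|\varphi_t|\big)\,d\fm.
\]
Integrating \eqref{gn} in time then gives
\begin{equation}\label{gain}
\Big(\int_{C_d}f^{2\sigma}d\fm\Big)^{1/\sigma}\le NM\int_{C_d}(v-k)_+^2\big(|\nabla\varphi|^2+|\varphi_t|\big)\,d\fm.
\end{equation}
Let $d/2\le d'<d''<d$ and $l>0$. For $i\geq0$, put
\[
d_i=d'+2^{-i}(d''-d'),\qquad k_i=(1-2^{-i})l,\qquad Y_i=\int_{C_{d_i}}(v-k_i)_+^2\,d\fm.
\]
Then $\fm(\{v>k_{i+1}\}\cap C_{d_i})\le4^{i+1}l^{-2}Y_i$. We use H\"older's inequality and \eqref{gain}, with $k=k_{i+1}$ and a cut-off function between $C_{d_{i+1}}$ and $C_{d_i}$. With $\theta=1-1/\sigma$, this yields
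\[
Y_{i+1}\le NM16^i(d''-d')^{-2}l^{-2\theta}Y_i^{1+\theta}.
\]
By induction, $Y_i\le16^{-i/\theta}Y_0$ for all $i$ if $l^{2\theta}\geq16^{1/\theta}NM(d''-d')^{-2}Y_0^\theta$. Consequently,
\[
\sup_{C_{d'}}v_+\le\Big(\frac M{d''-d'}\Big)^N\Big(\int_{C_{d''}}v_+^2\,d\fm\Big)^{1/2}.
\]
This settles the case $p=2$. For $p<2$, Young's inequality gives
\[
\sup_{C_{d'}}v_+\le\frac12\sup_{C_{d''}}v_++\Big(\frac M{d''-d'}\Big)^N\Big(\int_{C_d}v_+^p\,d\fm\Big)^{1/p},
\]
where $N$ now depends also on $p$. Iterate this along radii increasing from $d/2$ to $3d/4$, with gaps in a geometric progression of ratio $(2/3)^{1/N}$. The first term tends to zero because $v_+$ is bounded in $C_{3d/4}$. The remaining terms form a convergent geometric series, whose sum gives the asserted bound.
\end{proof}

\end{document}
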